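# The law of the permanent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem for the logarithm of the permanent of an $n\times n$ matrix with i.i.d. centered entries. It covers real Gaussian, complex Gaussian and uniform $\pm1$ entries. The logarithmic correction to the mean and the variance are both one third of their values for the determinant. In particular, a random sign matrix has $|\operatorname{per}X|=n^{-1/6+o(1)}\sqrt{n!}$ with probability $1-o(1)$.

## 1. Introduction

Balogh and Nguyen [BN] proved a law of large numbers for permanents of positive stationary arrays, and asked for central limit theorems for logarithmic permanents. For i.i.d. entries with nonzero mean, such theorems are classical [Jn, RW]. We treat i.i.d. entries with mean zero, where the permanent is governed by cancellation. The corresponding law for the determinant is due to Nguyen and Vu [NV].

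The best previous results for the centered permanent were as follows.

- For random signs, Tao and Vu [TV] proved that $|\operatorname{per}X|=n^{(1/2+o(1))n}$ with probability $1-o(1)$. Chen [Ch] improved the lower bound to $e^{-Cn}\sqrt{n!}$. Hunter, Kwan and Sauermann [HKS] showed that each single value has exponentially small probability.
- For Gaussian entries, Koehler and Leung [KL] proved the anticoncentration conjecture of Aaronson and Arkhipov [AA]. Their result gives $\log|\operatorname{per}X|^2=\log n!+O_P(\log n)$.
- Aaronson conjectured that the Gaussian permanent is asymptotically lognormal. Rivin's simulations [Ri] supported this in the complex case and cast doubt on it in the real case.

Let $\mathbb K=\mathbb R$ and $\beta=1$, or $\mathbb K=\mathbb C$ and $\beta=2$. Let $g$ be a standard $\mathbb K$-Gaussian, so that $\mathbb E|g|^2=1$. Call a $\mathbb K$-valued random variable $\xi$ *admissible* if $\mathbb E|\xi|^4<\infty$ and $\mathbb E\,\xi^a\bar\xi^b=\mathbb E\,g^a\bar g^b$ whenever $a+b\le3$. Every symmetric real variable with variance one and finite fourth moment is admissible. So is a uniform point of the unit circle.

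**Theorem 1.** *Let $X$ be an $n\times n$ matrix of independent copies of a fixed admissible $\xi$. Then*
$$\frac{\log|\operatorname{per}X|^2-\log n!+\frac1{3\beta}\log n}{\sqrt{\frac2{3\beta}\log n}}\ \Longrightarrow\ \mathcal N(0,1).$$

For the determinant the two constants are $1/\beta$ and $2/\beta$. The laws differ even though the Gaussian permanent and determinant have the same second and fourth moments. We do not obtain a rate of convergence, and we do not treat nonzero third moments or dependent arrays.

The factor $1/3$ comes from the upper edge of the singular value spectrum. Let $\mu_1\ge\dots\ge\mu_n$ be the eigenvalues of $M=X^*X/n$, and write $\mathbb E_\mu$ for conditional expectation given them. Put $\ell=\log n$, $\gamma(\sigma)=4+\sigma n^{-2/3}$, and
$$L(\sigma)=\log|\det(\gamma(\sigma)-M)|-n-\tfrac12\sigma n^{1/3}+\tfrac16\sigma^{3/2}+\tfrac16\big(\tfrac2\beta-1\big)\ell .$$

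**Theorem 2.** *Let $X$ be Gaussian and $S=\mathbb E_\mu|\operatorname{per}X|^2/n!$. There is a standard $\mathbb K$-Gaussian $g_n$ such that*
$$\operatorname{per}X=(1+o_P(1))\sqrt{n!\,S}\;g_n,\qquad \log S=-\frac{\ell}{3\beta}-L(\ell^{0.02})+O_P(\ell^{0.42}).$$

**Method and credit.** Sections 2–4 treat Gaussian $X$ by a second moment argument conditioned on the spectrum. Such conditioning is familiar from spin glasses [BS], and Du and Huang have used a related comparison for the critical Sherrington–Kirkpatrick model. Section 3 parallels the contour analysis of the spherical model [BL, La]. Representation theory and Gaussian integrals of hafnians were applied to unconditional moments of permanents in [Ne, F+].

Section 5 transfers the result to admissible entries by Lindeberg's method, with an interpolation as in [KY]. We apply it to a weighted array of all minors, whose derivatives are bounded deterministically by the array itself.

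**Notation.** Set $\theta=\beta/2$ and $N=\theta n$. "Whp" means with probability $1-o(1)$. Constants $c,C>0$ may change from line to line, and $\varepsilon>0$ is fixed and arbitrarily small. The rising factorial is $(x)_k$. Until Section 5, $X$ is Gaussian.

## 2. Tools

### 2.1. Results we cite

**(A) The soft edge.** If $\sigma=\sigma_n$ is deterministic and $(\log\ell)^2\ll\sigma\ll\ell^2$, then
$$L(\sigma)\big/\sqrt{2\ell/(3\beta)}\Longrightarrow\mathcal N(0,1).$$
This is [CL, Theorem 1.1] for square matrices. Also, $n^{2/3}(\mu_i-4)$ is tight for each fixed $i$ [So].

**(B) Poincaré inequality.** On $SO(n)$ and $SU(n)$ with the Hilbert–Schmidt metric, $\operatorname{Var}f\le(C/n)\,\mathbb E|\nabla f|^2$ [Me, Ch. 5].

The next three items are classical; see [Ja], [Ma, VI.10 and VII] and [FK, XI–XII].

**(C) Zonal polynomials.** Let $P_\lambda$ be the monic Jack polynomial with parameter $1/\theta$. It is zonal for $\beta=1$ and Schur for $\beta=2$, and we evaluate it on matrices through their eigenvalues. Its coefficients are nonnegative and its exponents are dominated by $\lambda$. For $d\le4$ and $|\lambda|\le2n$ we have $P_\lambda(1^d)\le n^C$. Put
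$$[x]_\lambda=\prod_a(x-\theta(a-1))_{\lambda_a},\qquad H_\lambda=\prod_{s\in\lambda}(\operatorname{arm}(s)+\theta\operatorname{leg}(s)+1).$$
Then $e^{\operatorname{tr}A}=\sum_\lambda P_\lambda(A)/H_\lambda$. The dual polynomials $P^*_\lambda$ are positive multiples of $P_\lambda$, and
$$\prod_{a,i}(1-z_ax_i)^{-\theta}=\sum_\lambda P_\lambda(z)P^*_\lambda(x),\qquad \mathbb EP^*_\lambda(M)=\frac{[N]_\lambda^2}{N^{|\lambda|}H_\lambda}.\tag{1}$$
For independent Haar orthogonal (respectively unitary) matrices $O_1,O_2$, the average of $\exp(\beta\operatorname{Re}\operatorname{tr}A^*O_1XO_2)$ has the form $\sum_\lambda c_\lambda P_\lambda(A^*A)P_\lambda(X^*X)$.

**(D) Circular ensembles.** Let $dZ$ be the invariant probability measure on symmetric unitary $d\times d$ matrices if $\beta=1$, and on $U(d)$ if $\beta=2$. This manifold has dimension $D=d+\theta d(d-1)$. The $P_\lambda$ with at most $d$ parts are orthogonal, with
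$$\int|P_\lambda|^2\,dZ=\frac{P_\lambda(1^d)H_\lambda}{[\theta(d-1)+1]_\lambda}.$$
Let $\Delta_\lambda(Z)=\prod_a(\det Z_{[a]})^{\lambda_a-\lambda_{a+1}}$, where $Z_{[a]}$ is the leading $a\times a$ block. The average of $\Delta_\lambda$ under conjugation by $O(d)$ (respectively $U(d)$) is $P_\lambda/P_\lambda(1^d)$.

**(E) Fock space.** Let $t\in\{2,4\}$ and $d=t/\beta$. Let $\mathcal S_t$ be the space of complex symmetric $t\times t$ matrices $Q$. If $\beta=2$, we also require $Q_{ab}=0$ for $a\equiv b\pmod2$, so that $Q$ is determined by the block $W=(Q_{ab})_{a\text{ odd},\,b\text{ even}}$. Write $Q\circ Q'=QQ'^*/2$ if $\beta=1$, and $Q\circ Q'=WW'^*$ if $\beta=2$.

Let $\nu$ be the Gaussian measure on $\mathcal S_t$ with density proportional to $e^{-\operatorname{tr}QQ^*/2}$. The unitary group acts by $Q\mapsto UQU^T$ (respectively $W\mapsto UWU'$). Holomorphic polynomials split orthogonally in $L^2(\nu)$ into inequivalent irreducible spaces, indexed by partitions $\lambda$ with at most $d$ parts. The space indexed by $\lambda$ has degree $|\lambda|$ and reproducing kernel $P_\lambda(Q\circ Q')/H_\lambda$. Let $\Pi_\lambda$ be the projection onto it.

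The eigenvalues $y_1\ge\dots\ge y_d$ of $Q\circ Q$ have density proportional to $e^{-\sum y_a}\prod_{a<b}|y_a-y_b|^\beta$. The eigenvalues of $QQ^*$ are the numbers $y_a/\theta$.

### 2.2. Conditional moments

Define
$$\zeta_\lambda=P_\lambda(M)/\mathbb EP_\lambda(M)\ \ge0 .$$
Take vector variables $u^a,v^a\in\mathbb R^n$ for $1\le a\le t$. Let $X^{(a)}=X$ for odd $a$ and $X^{(a)}=\bar X$ for even $a$. For real polynomials $p(u)$ and $q(v)$, put
$$[p,q]=p(\partial_u)q(\partial_v)\,e^{\sum_a(u^a)^TX^{(a)}v^a}\Big|_{0},\qquad \hat p(Q)=p(\partial_u)\,e^{\frac12\sum_{a,b}Q_{ab}\,u^a\cdot u^b}\Big|_0\quad(Q\in\mathcal S_t).$$
Thus $\hat p$ is computed by Wick's rule, with $u^a_i$ and $u^b_j$ contracting to $Q_{ab}\delta_{ij}$.

If $p=\prod_a\prod_{i\in I_a}u_i^a$ and $q=\prod_a\prod_{j\in J_a}v^a_j$, then $[p,q]=\prod_a\operatorname{per}X^{(a)}_{I_a,J_a}$. In $\hat p$, an index lying in exactly two sets $I_a,I_b$ contributes the factor $Q_{ab}$. An index lying in four sets contributes
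$$h=Q_{12}Q_{34}+Q_{13}Q_{24}+Q_{14}Q_{23}.$$

**Lemma 3.** $\mathbb E_\mu[p,q]=\sum_\lambda\zeta_\lambda\langle\Pi_\lambda\hat q,\Pi_\lambda\hat p\rangle$.

*Proof.* For $\beta=1$, (C) gives
$$\mathbb E_\mu e^{\operatorname{tr}A^TX}=\sum_\lambda\zeta_\lambda P_\lambda(A^TA/2)/H_\lambda,$$
where the constants are identified by taking the full Gaussian expectation. For $\beta=2$ it gives
$$\mathbb E_\mu e^{\operatorname{tr}A^TX+\operatorname{tr}B^T\bar X}=\sum_\lambda\zeta_\lambda P_\lambda(A^TB)/H_\lambda$$
when $B=\bar A$, and hence for all $A,B$ by analyticity.

Let $Q_u\in\mathcal S_t$ have entries $u^a\cdot u^b$ in the allowed positions. Substituting the appropriate sums of $u^a(v^a)^T$ for $A$ and $B$, we get in both cases
$$\mathbb E_\mu e^{\sum_a(u^a)^TX^{(a)}v^a}=\sum_\lambda\zeta_\lambda P_\lambda(Q_u\circ Q_v)/H_\lambda.$$
The functional $f\mapsto p(\partial_u)f(Q_u)|_0$ sends the full reproducing kernel $e^{\operatorname{tr}(\,\cdot\,\circ Q)}$ to $\overline{\hat p(Q)}$. It therefore equals $\langle f,\hat p\rangle$. Expanding each kernel in an orthonormal basis proves the lemma. ∎

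Monomials are orthogonal in $L^2(\nu)$, and each nonzero term in the multinomial expansion of $h^m$ has norm $m!$. Hence, for $|I|=|J|=m$,
$$\mathbb E|\operatorname{per}X_{I,J}|^4=\|h^m\|^2\le(m+1)!^2.\tag{2}$$

**Lemma 4.** *Let $\mathcal A$ be a set of partitions with at most $d$ parts and size at most $2n$. Let $\Omega$ be the set of $Q$ such that $\max_a|y_a-\lambda_a|\le\sqrt n\,\ell$ for some $\lambda\in\mathcal A$. For large $n$ and every polynomial $f$,*
$$\sum_{\lambda\in\mathcal A}\|\Pi_\lambda f\|^2\le2\int_\Omega|f|^2\,d\nu .$$

*Proof.* The set $\Omega$ is invariant, so Schur's lemma gives $\int_\Omega|f|^2d\nu=\sum_\lambda\pi_\lambda\|\Pi_\lambda f\|^2$. Taking traces shows that $\pi_\lambda$ is the probability of $\Omega$ under the density proportional to $P_\lambda(y)e^{-\sum y_a}\prod_{a<b}|y_a-y_b|^\beta$.

For ordered $y$ we have $y^\lambda\le P_\lambda(y)\le n^Cy^\lambda$. Integrating over $y_a\in\lambda_a+2(d-a)+[1,2]$ shows that the total mass is at least $n^{-C}\prod\lambda_a!$. By gamma tail bounds, the region $\max_a|y_a-\lambda_a|>\sqrt n\,\ell$ has mass at most $n^Ce^{-c\ell^2}\prod\lambda_a!$. So $\pi_\lambda\ge1/2$ for $\lambda\in\mathcal A$. ∎

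## 3. Zonal polynomials at the soft edge

Fix $d\le4$. For $\gamma>\mu_1$ put
$$B_a(k,\gamma)=\frac{(N\gamma)^k\,(\theta(d-a)+1)_k}{(N-\theta(a-1))_k^2}\,\det(1-M/\gamma)^{-\theta}.$$

**Lemma 5.** *Let $\gamma_1,\dots,\gamma_d>\mu_1$ and $R_i=\operatorname{diag}_a\sqrt{\mu_i/(\gamma_a-\mu_i)}$. If $\lambda$ has at most $d$ parts, then*
$$\zeta_\lambda=\mathcal I_\lambda\prod_aB_a(\lambda_a,\gamma_a),\qquad \mathcal I_\lambda=\int\prod_i\det\big(1+R_i(1-Z)R_i\big)^{-\theta}\;\overline{\Delta_\lambda(Z)}\,dZ.$$
*With $r=\min_a\mu_{24}/(\gamma_a-\mu_{24})$, the integrand has modulus at most $(1+r^2\|1-Z\|_{HS}^2)^{-6}$. In particular, $|\mathcal I_\lambda|\le\min(1,Cr^{-D})$.*

*Proof.* Let $\Gamma=\operatorname{diag}(\gamma_a)$. Expand $\prod_i\det(1-\mu_i\Gamma^{-1/2}Z\Gamma^{-1/2})^{-\theta}$ by (1), and integrate against $\overline{\Delta_\lambda}$.

The measure is invariant under $Z\mapsto TZT$ for diagonal unitary $T$. So only monomials with the same weight as $\Delta_\lambda$ contribute, and on these $\Gamma$ produces the factor $\prod\gamma_a^{-\lambda_a}$. By (D), the integral equals
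$$\prod_a\gamma_a^{-\lambda_a}\cdot P_\lambda^*(M)\,H_\lambda/[\theta(d-1)+1]_\lambda.$$
Together with (1), this is the stated formula.

The matrix $A=R_i(1-Z)R_i$ satisfies $A+A^*\ge0$. Therefore
$$|\det(1+A)|^2\ge\det(1+A^*A)\ge1+\|A\|_{HS}^2.$$
For $i\le24$ we have $\|A\|_{HS}\ge r\|1-Z\|_{HS}$. The bounds follow because $|\Delta_\lambda|\le1$, $\theta\ge1/2$ and $D\le10$. ∎

For $k\ge N/2$,
$$\frac{B_a(k+1,\gamma)}{B_a(k,\gamma)}=\frac\gamma4\Big(1-\Big(\frac{k-N}{k+N}\Big)^2\Big)\big(1+O(1/n)\big).\tag{3}$$
Let $k=N+\theta\alpha n^{2/3}$ with $|\alpha|\le\ell$, and let $0\le\sigma\le\ell$. Stirling's formula at $k=\lfloor N\rfloor$, followed by (3), gives
$$\log B_a(k,\gamma(\sigma))=\Big(\frac12+\theta(d-a)+\frac{1-\theta}6\Big)\ell+\theta\phi(\alpha,\sigma)-\theta L(\sigma)+O(1),$$
where
$$\phi(\alpha,\sigma)=\frac{\alpha\sigma}4+\frac{\sigma^{3/2}}6-\frac{\alpha^3}{12}.$$
Writing $\lambda_a=N+\theta\alpha_an^{2/3}$ and summing over $a$, we obtain
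$$\log\prod_aB_a(\lambda_a,\gamma(\sigma_a))=\Big(\frac{2D}3-\frac{\theta d^2}6\Big)\ell+\theta\sum_a\big(\phi(\alpha_a,\sigma_a)-L(\sigma_a)\big)+O(1).\tag{4}$$

From now on, $\sigma_-=\ell^{0.02}$ and $\sigma_+=\ell^{0.4}$.

**Proposition 6.** *Let $d=4/\beta$. Whp, every $\lambda$ with at most $d$ parts and $2n-\ell^2\le|\lambda|\le2n$ satisfies $\zeta_\lambda\le n^{-4/(3\beta)+\varepsilon}$. If in addition $\max_a|\lambda_a-N|\ge n^{2/3}\ell$, then $\zeta_\lambda\le n^{-10}$.*

*Proof.* Comparing coefficients of $z^\lambda$ in (1) gives $P^*_\lambda(M)\le\prod_aP^*_{(\lambda_a)}(M)$. The explicit expectations in (1) then give $\zeta_\lambda\le n^C\prod_a\zeta_{(\lambda_a)}$.

By Markov's inequality, whp $\zeta_{(k)}\le n^2$ for all $k\le2n$. Lemma 5 with $d=1$, combined with (3), (4) and (A), also gives whp
$$\zeta_{(N+\delta)}\le n^C\exp\big(\delta\sigma_-n^{-2/3}-c\,\delta^3/n^2\big)\qquad(0\le\delta\le2n-N).$$
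Suppose that $\max_a|\lambda_a-N|\ge An^{2/3}\ell^{1/3}$. Since $\sum_a(\lambda_a-N)=O(\ell^2)$, we have $\lambda_1-N\ge\frac A4n^{2/3}\ell^{1/3}$. So $\zeta_\lambda\le n^{-10}$ if $A$ is a large enough constant.

For the remaining $\lambda$ we have $|\alpha_a|\le2A\ell^{1/3}$. Fix a small $\eta>0$. Let $\sigma_a$ be the least positive multiple of $\eta\ell^{2/3}$ that is at least $\min(\alpha_a,0)^2$. Since $\phi(\alpha,\min(\alpha,0)^2)\le0$ and $\partial_\sigma\phi=(\alpha+\sqrt\sigma)/4$, we get $\phi(\alpha_a,\sigma_a)\le CA\eta\ell$.

Only boundedly many values of $\sigma_a$ occur. By (A), whp all of them satisfy $\gamma(\sigma_a)>\mu_1$ and $|L(\sigma_a)|\le\eta\ell$, and $r\ge n^{2/3}/\ell$. Now apply Lemma 5 and (4), noting that $\theta d^2/6=4/(3\beta)$. ∎

For $|I|=|J|=m$, put $S_m=\mathbb E_\mu|\operatorname{per}X_{I,J}|^2/m!$. Thus $S=S_n$.

**Proposition 7.** *Whp,*
$$\log S=-\frac{\ell}{3\beta}-L(\sigma_-)+O(\ell^{0.42}),$$
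*and $S_m=(1+O(n^{-c}))S$ for all $n-\ell^2\le m\le n$. In particular, $S=n^{-1/(3\beta)+o(1)}$ whp.*

*Proof.* Take $d=2/\beta$. For $\gamma=\gamma(\sigma)>\mu_1$, put
$$r_i=\frac{\mu_i}{\gamma-\mu_i},\qquad T(\sigma)=\sum_ir_i,\qquad U(\sigma)=\sum_ir_i(1+r_i).$$
Both $T$ and $U$ are decreasing, and $T'=-n^{-2/3}U/\gamma$.

*Step 1: bounds on $T$ and $U$.* The eigenvalue density is proportional to $\prod_i\mu_i^{\theta-1}e^{-N\mu_i}\prod_{i<j}|\mu_i-\mu_j|^{2\theta}$. Let $\chi(\mu_1)$ equal $1$ below $\gamma(\sigma_-/8)$, equal $0$ above $\gamma(\sigma_-/4)$, and be linear in between.

For $\sigma\in\{\sigma_-/2,\sigma_-\}$, integrate by parts along the vector field $(\chi r_i)_i$. Since $(r_i-r_j)/(\mu_i-\mu_j)=(1+r_i)(1+r_j)/\gamma$, this gives
$$\mathbb E\,\chi\big[\theta(T-n)^2-\theta\sigma n^{1/3}T+(1-\theta)U\big]=-\gamma\,\mathbb E[r_1\chi']=O(n^{4/3}).$$
As $\theta\le1$, it follows that $\mathbb E\chi(T-n)^2\le C\sigma_-n^{4/3}$. So $T=n+O_P(\sqrt{\sigma_-}\,n^{2/3})$ at both points. Taking the difference gives $U(\sigma_-)=O_P(n^{4/3}/\sqrt{\sigma_-})$.

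*Step 2: choice of contour.* The function $\Lambda(\sigma)=\sigma^{3/2}/6-L(\sigma)$ is convex, and on $[\sigma_-,\sigma_+]$
$$\Lambda'=\frac{n-T}{\gamma n^{2/3}}+o(1).$$
By (A), $\Lambda(\sigma_+)-\Lambda(\sigma_-)=(1/6+o_P(1))\sigma_+^{3/2}$. Hence $\Lambda'(\sigma_+)\ge\sqrt{\sigma_+}/7$ whp.

By Step 1 and continuity, whp there is $\sigma_*\in[\sigma_-,\sigma_+]$ with $T(\sigma_*)=n-\sigma_-n^{2/3}$. Since $|\Lambda'|\le\sigma_-$ on $[\sigma_-,\sigma_*]$,
$$\Lambda(\sigma_*)=-L(\sigma_-)+O(\ell^{0.42}).\tag{5}$$
Take every $\gamma_a$ equal to $\gamma(\sigma_*)$. Then whp $\sum_ir_i^2\le n^{4/3}$ and $r_{24}\ge n^{2/3}/\sigma_+$.

*Step 3: a Fourier integral.* Let $e^{\mathrm i\varphi_a}$ be the eigenvalues of $Z$. By (D),
$$\mathcal I_\lambda=c_0\int_{[-\pi,\pi]^d}\prod_{a,i}\big(1+r_i(1-e^{\mathrm i\varphi_a})\big)^{-\theta}\,\frac{P_\lambda(e^{-\mathrm i\varphi})}{P_\lambda(1^d)}\prod_{a<b}|e^{\mathrm i\varphi_a}-e^{\mathrm i\varphi_b}|^\beta\,d\varphi .$$
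Call $\lambda$ *central* if $\max_a|\lambda_a-N|\le n^{0.6}$. For central $\lambda$, we compare this integral with
$$\mathcal I_*=c_0\int_{\mathbb R^d}\prod_{a,i}(1-\mathrm i r_i\varphi_a)^{-\theta}\,e^{-\mathrm iN\sum_a\varphi_a}\prod_{a<b}|\varphi_a-\varphi_b|^\beta\,d\varphi .$$
The ratio $P_\lambda/P_\lambda(1^d)$ is a convex combination of monomials with exponents in $[\lambda_d,\lambda_1]$. On $|\varphi|\le n^{-2/3+0.01}$, the two integrands therefore agree up to a relative error $O(n|\varphi|^2+n^{0.6}|\varphi|)=O(n^{-c})$.

Everywhere, both integrands are bounded by $C(1+r_{24}|\varphi|)^{-12}|\varphi|^{D-d}$. Thus
$$|\mathcal I_\lambda-\mathcal I_*|\le n^{-2D/3-c},\qquad|\mathcal I_*|\le C\sigma_+^Dn^{-2D/3}.\tag{6}$$

*Step 4: a lower bound.* Let $g_i$ be independent standard Gaussian vectors in $\mathbb K^d$, and let $Y=\theta\sum_ir_ig_ig_i^*$. By Fourier inversion on Hermitian $d\times d$ matrices over $\mathbb K$, the integral $\mathcal I_*$ is a positive constant times the density of $Y$ at $N\cdot1$.

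Split $Y=Y'+Y''$, where $Y'$ consists of the first four terms. Then $N-\mathbb EY''=\theta(\sigma_-+O(1))n^{2/3}$, and the entries of $Y''$ have variance $O(n^{4/3})$. With probability at least $1/2$, all eigenvalues of $N-Y''$ therefore lie in $[\sigma_-n^{2/3}/4,\ 2\sigma_-n^{2/3}]$.

The space $\mathbb K^d$ has real dimension two. So for $i\le4$, the density of $\sqrt{r_i}\,g_i$ is at least $r_4/r_1\ge1/\sigma_+$ times that of $\sqrt{r_4}\,g_i$. The density of $Y'$ at a positive definite $A$ is thus at least $\sigma_+^{-4}$ times the Wishart density
$$c\,r_4^{-D}\det(A/r_4)^\kappa e^{-\operatorname{tr}A/r_4},$$
where $\kappa=1/2$ for $\beta=1$ and $\kappa=3$ for $\beta=2$. It follows that
$$\mathcal I_*\ge n^{-2D/3}e^{-C\sigma_-\sigma_+}.\tag{7}$$

*Step 5: summing over $\lambda$.* Let $\zeta_*=\mathcal I_*\prod_aB_a(\lfloor N\rfloor,\gamma(\sigma_*))$. By (3), (6) and (7), $\zeta_\lambda=(1+O(n^{-c}))\zeta_*$ for all central $\lambda$. By (4)–(7) and $\theta d=1$,
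$$\log\zeta_*=-\frac{\ell}{3\beta}-L(\sigma_-)+O(\ell^{0.42}).$$
Lemma 3 with $t=2$ gives $S_m=\sum_\lambda w_\lambda\zeta_\lambda$, where the weights $w_\lambda=\|\Pi_\lambda Q_{12}^m\|^2/m!$ sum to one. If $\beta=2$, only the central partition $(m)$ occurs.

If $\beta=1$, a noncentral $\lambda$ has $\lambda_1-\lambda_2\ge n^{0.6}$. The singular values of $Q$ lie within $\max_a|Q_{aa}|$ of $|Q_{12}|$. Under the probability measure $|Q_{12}|^{2m}d\nu/m!$, the variable $|Q_{12}|^2$ is Gamma$(m+1)$ and the diagonal entries remain Gaussian. So the event $y_1-y_2\ge n^{0.6}/2$ has probability at most $e^{-n^c}$.

By Lemma 4, the noncentral partitions have total weight at most $2e^{-n^c}$. Since $\mathbb E\zeta_\lambda=1$, whp they contribute at most $n^{-10}$ to each $S_m$. ∎

## 4. Gaussian cofactors

For a homogeneous polynomial $f$ on $\mathcal S_4$, define
$$\|f\|_\mu=\frac{n^{\,n-\deg f/2}}{n!}\Big(\sum_\lambda\zeta_\lambda\|\Pi_\lambda f\|^2\Big)^{1/2}.$$
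The *pairings* are $\{Q_{12},Q_{34}\}$, $\{Q_{13},Q_{24}\}$ and $\{Q_{14},Q_{23}\}$. The next lemma says that, once the spectrum is fixed, only matrices $Q$ concentrated on a single pairing matter.

**Lemma 8.** *Whp the following holds. Let $m\ge n-\ell^{3/2}$, and let $G$ be a monomial of degree $s\le2(n-m)$ in the off-diagonal entries of $Q$. Suppose that, for each pairing, at least $\omega$ factors of $G$ lie outside that pairing, where $0\le\omega\le4$. Then*
$$\|h^mG\|_\mu\le n^{\varepsilon-\omega/3}S.$$

*Proof.* By orthogonality of monomials and (2), $\|h^mG\|^2\le(m+s)^s(m+1)!^2\le Cn^{s+2}m!^2$. Let $\Omega=\{Q:\|QQ^*-n\|\le3n^{2/3}\ell\}$. Proposition 6 and Lemma 4 give
$$\sum_\lambda\zeta_\lambda\|\Pi_\lambda h^mG\|^2\le2n^{-4/(3\beta)+\varepsilon}\int_\Omega|h^mG|^2d\nu+Cn^{s-8}m!^2.\tag{8}$$
On $\Omega$, every entry of $Q$ has modulus at most $\sqrt n(1+n^{-1/4})$. In particular $|G|^2\le2n^s$.

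Put $E=\frac12\operatorname{tr}QQ^*-2|h|$. Since $x^me^{-x}\le m!$,
$$|h|^{2m}e^{-\operatorname{tr}QQ^*/2}\le m!^2e^{-E}.$$
The set $\Omega$ has polynomial volume. So the region $E>\ell^2$ contributes at most $n^{s-10}m!^2$ to the integral in (8).

Now let $Q\in\Omega$ with $E\le\ell^2$. After multiplying $Q$ by a phase, we may assume $h\ge0$. Then
$$E=\tfrac12\sum_a|Q_{aa}|^2+|Q_{34}-\bar Q_{12}|^2+|Q_{24}-\bar Q_{13}|^2+|Q_{23}-\bar Q_{14}|^2 .$$
Up to $O(\sqrt n\,\ell)$, the first row of $QQ^*$ is therefore
$$\big(|Q_{12}|^2+|Q_{13}|^2+|Q_{14}|^2,\ \ 2Q_{13}Q_{14},\ \ 2Q_{12}Q_{14},\ \ 2Q_{12}Q_{13}\big).$$
This row also equals $(n,0,0,0)+O(n^{2/3}\ell)$. Hence one of $|Q_{12}|,|Q_{13}|,|Q_{14}|$ is at least $\sqrt n/2$. The four off-diagonal variables outside its pairing then have modulus at most $b=Cn^{1/6}\ell$. It follows that $|G|^2\le2n^s(b^2/n)^\omega$.

It remains to integrate $|h|^{2m}$ over such a region, say $\{|Q_{13}|,|Q_{14}|\le b\}$. Monomials remain orthogonal on this region. Moreover, $\sum_{k\ge0}\mathbb P(\text{Gamma}(k+1)\le b^2)=b^2$. Expanding $h^m$ bounds the integral by $m!^2b^4$ if $\beta=1$. If $\beta=2$, then $Q_{13}=Q_{24}=0$ and the bound is $m!^2b^2$.

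Thus (8) is at most $n^{s-2/(3\beta)-2\omega/3+2\varepsilon}m!^2$. To finish, use $n^{n-m}m!/n!=1+o(1)$ and $S=n^{-1/(3\beta)+o(1)}$, and rename $\varepsilon$. ∎

For $|I|=|J|=n-k$, let $a(I,J)=n^{k/2}\operatorname{per}X_{I,J}/\sqrt{n!}$. By Lemma 3 and Cauchy–Schwarz, a product of four such normalized minors, with the second and fourth conjugated, satisfies
$$|\mathbb E_\mu\,a_1\bar a_2a_3\bar a_4|\le\|\hat p\|_\mu\,\|\hat q\|_\mu .\tag{9}$$
Here $p$ and $q$ are its row and column monomials. The same bound holds for $[p,q]$, with the same normalization, for any homogeneous $p,q$ of that degree.

For $|J|=|I|+1$, define the cofactor vector $\psi(I,J)\in\mathbb K^n$. Its $j$th coordinate is $n^{-1/2}a(I,J\setminus j)$ for $j\in J$, and $0$ otherwise. Expansion along a row $i\in I$ gives
$$\psi(I,J)=n^{-1/2}\sum_{j\in J}x_{ij}\,\psi(I\setminus i,J\setminus j).\tag{10}$$

**Proposition 9.** *Fix $C_0$. There is an event $\mathcal E$ of probability $1-o(1)$ such that, whp, all $\psi=\psi(I,J)$ and $\psi'=\psi(I',J')$ with $|I|,|I'|\ge n-C_0\ell$ satisfy:*

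1. $\mathbb E_\mu\|\psi\|^4\le n^\varepsilon S^2$;
2. $\mathbb E_\mu|\langle\psi,\psi'\rangle|^2\le n^{-1/4}S^2$ *if* $J\ne J'$;
3. $\mathbb E_\mu\big[\mathbf 1_{\mathcal E}(\|\psi\|^2-S)^2\big]\le n^{-c}S^2$.

*Proof.* Part 1 follows from (9) and Lemma 8 with $\omega=0$.

For part 2, expand $\langle\psi,\psi'\rangle\langle\psi',\psi\rangle$ as a sum over coordinates $j,j'$. If $j\ne j'$, then $\hat q$ contains the factor $Q_{12}Q_{34}$. A column in $J\triangle J'$ supplies a further factor $Q_{14}$ or $Q_{23}$. So Lemma 8 applies to $\hat q$ with $\omega=1$. The terms with $j=j'$ have total weight at most $1/n$, and for these $\omega=0$ suffices.

We prove part 3 in two steps.

*Step 1: averaging.* Given the other rows, (10) expresses $\|\psi(I,J)\|^2$ as a Gaussian quadratic form in row $i$. With probability $1-2e^{-c\ell^3}$, it differs from its mean by at most $\ell^3$ times the Hilbert–Schmidt norm of its matrix. Let $\mathcal E$ be the event that this holds for all triples $(I,J,i)$ with $|I|\ge n-(C_0+1)\ell$. There are $e^{O(\ell^2)}$ such triples, so $\mathbb P(\mathcal E)\to1$. Parts 1 and 2, with a larger $C_0$, give
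$$\mathbb E_\mu\Big[\mathbf 1_{\mathcal E}\Big(\|\psi(I,J)\|^2-\frac1n\sum_{j\in J}\|\psi(I\setminus i,J\setminus j)\|^2\Big)^2\Big]\le n^{-1/5}S^2 .$$
Apply this twice, and average over the two deleted rows. This replaces $\|\psi\|^2$ by $(1+O(\ell/n))A$, where $A$ is the average of $|a(I_1,J_1)|^2$ over $I_1\subset I$ and $J_1\subset J$ of size $|I|-2$.

By Proposition 7, $\mathbb E_\mu A=(1+O(n^{-c}))S$. It remains to bound the conditional variance of $A$.

*Step 2: rotations.* The function $A$ is invariant under multiplying any row or column by a unit scalar. By (B),
$$\operatorname{Var}_\mu A\le\frac Cn\sum_{\mathcal D}\mathbb E_\mu(\mathcal DA)^2,$$
where $\mathcal D$ runs over infinitesimal real rotations of two rows or of two columns. In the complex case the diagonal generators act trivially, and the remaining generators are conjugate to real ones by diagonal unitaries.

Consider the rotation of rows $1$ and $2$, and let $\kappa=|I\cap\{1,2\}|$. If $\kappa=0$, then $\mathcal DA=0$. Up to normalization, $A=[p,q]$ with $t=2$, where $p$ is the average of $\prod_{i\in I_1}\pi_i$ and $\pi_i=u_i^1u_i^2$. The derivative $\mathcal D$ acts on $p$ by rotating each $z_a=u^a_1+\mathrm iu^a_2$. Direct calculation gives
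$$\mathcal D(\pi_1+\pi_2)=0,\qquad\mathcal D\pi_1=\pm\operatorname{Im}(z_1z_2),\qquad\mathcal D(\pi_1\pi_2)=\pm\tfrac12\operatorname{Im}(z_1^2z_2^2).$$
If $\kappa=2$, the terms of $p$ containing exactly one of $\pi_1,\pi_2$ combine into a multiple of $\pi_1+\pi_2$. So for $\kappa\in\{1,2\}$, the polynomial $\mathcal Dp$ is a constant times
$$\operatorname{Im}\big((z_1z_2)^\kappa\big)\cdot\operatorname{avg}_{I_1}\mathbf 1\big[I_1\supset I\cap\{1,2\}\big]\prod_{i\in I_1\setminus\{1,2\}}\pi_i .$$

Now square $\mathcal DA$, using the indices $a=3,4$ for the second copy. Under Wick's rule, $z_az_b$ contracts to $0$ and $z_a\bar z_b$ contracts to $2Q_{ab}$. The transform of $\operatorname{Im}((z_1z_2)^\kappa)\operatorname{Im}((z_3z_4)^\kappa)$ is therefore a fixed homogeneous polynomial $K$ of degree $2\kappa$ in $Q_{13},Q_{14},Q_{23},Q_{24}$ only.

So the row transform of $(\mathcal DA)^2$ is an average, over independent choices $I_1,I_2$, of terms that either vanish or equal a constant times
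$$h^{|I_1\cap I_2|-\kappa}\,(Q_{12}Q_{34})^j\,K,\qquad j=|I_1\setminus I_2|.$$
Lemma 8 applies to these terms with $\omega=\min(2\kappa,2j)$. The events $j=1$ and $j=0$ have probabilities $O(n^{-1})$ and $O(n^{-2})$. Hence the row transform has $\|\cdot\|_\mu$-norm at most $Cn^{\varepsilon-2\kappa/3}S$. The column transform has norm at most $n^\varepsilon S$. By (9),
$$\mathbb E_\mu(\mathcal DA)^2\le Cn^{2\varepsilon-2\kappa/3}S^2.$$
Column rotations are handled in the same way. There are $O(n^2)$ rotations with $\kappa=2$, and $O(n\ell)$ with $\kappa=1$. Therefore $\operatorname{Var}_\mu A\le Cn^{-1/3+2\varepsilon}S^2$. ∎

**Proof of Theorem 2.** Let $\psi_\varnothing=\psi([n-1],[n])$ and $V=\|\psi_\varnothing\|^2$. Then
$$\frac{\operatorname{per}X}{\sqrt{n!}}=\sum_jx_{nj}\,\psi_\varnothing(j).\tag{11}$$
The last row is independent of $\psi_\varnothing$, so $g_n=\operatorname{per}X/\sqrt{n!\,V}$ is exactly a standard Gaussian. Proposition 9 gives $V/S\to1$ in probability. Proposition 7 gives the formula for $\log S$. ∎

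By (A), we also obtain, for Gaussian $X$,
$$\frac{\log V+\ell/(3\beta)}{\sqrt{2\ell/(3\beta)}}\Longrightarrow\mathcal N(0,1).\tag{12}$$

## 5. Universality

### 5.1. The array of all minors

We keep the definitions of $\psi$ and $V$ for arbitrary $X$. A *word* is a finite sequence $w=(e_1,\dots,e_k)$ of positions in $[n]^2$. Put
$$\psi_w=n^{k/2}\,\partial_{e_1}\cdots\partial_{e_k}\psi_\varnothing.$$
Call $w$ *valid* if its rows are distinct and less than $n$, and its columns are distinct. In that case $\psi_w=\psi(I_w,J_w)$, where $I_w$ and $J_w$ are obtained from $[n-1]$ and $[n]$ by deleting those rows and columns. Otherwise $\psi_w=0$.

Let $w,v,v'$ be independent random words with i.i.d. uniform letters. Their lengths have laws
$$\mathbf P(|w|=k)=2^{-k-1},\qquad\mathbf P(|v|=k)=\mathbf P(|v'|=k)=\tfrac34\,4^{-k}.$$
Write $\mathbf E$ for the average over these words. We use three immediate properties.

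- Appending a uniform letter to one of the words gives a law with density at most $4$ relative to the original law.
- The concatenation $wv$ has density at most $2$ relative to $w$.
- Each word is empty with probability at least $1/2$.

Define
$$R(w,v,v')=\langle\psi_{wv},\psi_{wv'}\rangle-V\,\mathbf 1[v=v'=\varnothing],$$
$$y=(V,R),\qquad\|y\|^2=V^2+\mathbf E|R|^2,\qquad F=\frac{\mathbf E|R|^2}{\|y\|^2}\in[0,1].$$
Thus $F$ measures how far the vectors $\psi_w$ are from being orthogonal and of equal length. We have $\mathbf E\|\psi_w\|^4\le C\|y\|^2$. In particular $\|y\|>0$ for every $X$, because valid words of length $n-1$ give nonzero constant vectors.

**Lemma 10.** *For Gaussian $X$, $F\to0$ in probability.*

*Proof.* It suffices to show that $\mathbf E|R|^2=o_P(S^2)$.

A uniform word of length $k<n$ is valid with probability at most $\big(n!/(n^k(n-k)!)\big)^2$. By (2), the average of $\mathbb E\|\psi_w\|^4$ over words of any fixed length is therefore at most $n^2$. Triples of total length above $10\ell$ have probability $O(n^{-6})$. They contribute $O_P(n^{-4})=o_P(S^2)$.

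For shorter triples we apply Proposition 9 and Markov's inequality.

- If $v=v'=\varnothing$ and $w$ is valid, use part 3.
- If $v,v'$ are not both empty and one of $wv,wv'$ is invalid, then $R=0$.
- If $wv,wv'$ are both valid and have different column sets, use part 2.
- All other triples have total probability $O(1/n)$, and part 1 suffices. ∎

### 5.2. A deterministic Taylor estimate

For a position $e$, put
$$\rho_e^2=\|y\|^{-2}\,\mathbf E\big[|R(we,v,v')|^2+|R(w,ve,v')|^2+|R(w,v,v'e)|^2\big].$$
The first property of the random words gives, for *every* matrix $X$,
$$n^{-2}\sum_e\rho_e^2\le12F.\tag{13}$$

**Lemma 11.** *Add $t\in\mathbb K$ to the entry in position $e$. The error in the degree-three Taylor approximation of $F$, in the real coordinates of $t$, is at most*
$$Cn^{-2}|t|^4(F+\rho_e^2).$$
*Suppose that $|G|\le1$ and that the first four derivatives of $G$ are bounded by $\delta\le1$. Then the corresponding error for $G(\log\|y\|)$ is at most*
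$$Cn^{-2}|t|^4(1+\rho_e^2)\min\big(1,\ \delta\log(2+|t|)\big).$$
*Both bounds hold for all $t$, with $F$ and $\rho_e$ evaluated at the unperturbed matrix.*

*Proof.* Rescale the array so that $\|y\|=1$. Write $z=t/\sqrt n$, $\rho=\rho_e$ and $s=\sqrt{1+\rho}$. By multilinearity, $\psi_w$ becomes $\psi_w+z\psi_{we}$. Put
$$A_z(w,v,v')=zR(w,ve,v')+\bar zR(w,v,v'e)+|z|^2R(we,v,v').$$
The perturbed array $y_z=(V_z,R_z)$ is given by
$$V_z=(1+|z|^2)V+A_z(\varnothing,\varnothing,\varnothing),\qquad R_z=R+A_z-A_z(\varnothing,\varnothing,\varnothing)\,\mathbf 1[v=v'=\varnothing].\tag{14}$$
Along any ray, $y_z=y+|z|y_1+|z|^2y_2$ with $\|y_2\|\le Cs^2$. Since $\|\psi_{we}\|^2=V+R(we,\varnothing,\varnothing)$, Cauchy–Schwarz gives
$$\|y_1\|^2\le C\big(\mathbf E\|\psi_{we}\|^4\big)^{1/2}\big(\mathbf E\|\psi_w\|^4\big)^{1/2}\le Cs^2 .$$

*Case $|z|\le c/s$.* Here $\|y_z\|\in[1/2,2]$. For $1\le j\le4$, the $j$th radial derivatives of $F$ and of $G(\log\|y\|)$ are $O(s^j)$ and $O(\delta s^j)$ respectively. This proves the second bound, and the first bound when $\rho\ge1$.

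If $\rho\le1$, then (14) shows that $\mathbf E|R_z|^2$ is a quartic polynomial in $|z|$ with coefficients $O(F+\rho^2)$. The derivatives of $F$ of order at most four are then $O(F+\rho^2)$, as required.

*Case $|z|>c/s$.* We bound the function and its Taylor polynomial separately. The derivative estimates at zero already bound the Taylor terms as required.

Consider first the value of $F$. If $\rho\ge1$, then $F(y_z)\le1\le Cs^4|z|^4$. If $\rho\le1$, then $|z|\ge c$, so it suffices to show $F(y_z)\le C(F+\rho^2)$. This is trivial unless $F+\rho^2$ is small. When it is small, (14) gives
$$V_z\ge\tfrac12(1+|z|^2),\qquad\mathbf E|R_z|^2\le C(1+|z|^2)^2(F+\rho^2),$$
which proves the claim.

For $G$, note that (13) gives $s^2\le Cn$. Hence $\|y_z\|\le C(1+|t|^2)\|y\|$. Exchanging the two matrices gives $\|y\|\le C(1+|t|^2)\|y_z\|$. So $G(\log\|y\|)$ changes by at most $C\min(1,\delta\log(2+|t|))$. Since $s^4|z|^4\ge c$, the second bound follows. ∎

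### 5.3. Proof of Theorem 1

For $\tau\in[0,1]$, let $X^\tau$ have i.i.d. entries with law $(1-\tau)\operatorname{Law}(g)+\tau\operatorname{Law}(\xi)$. For bounded $\Phi$,
$$\frac{d}{d\tau}\mathbb E\Phi(X^\tau)=\sum_e\mathbb E\big[\Phi(X^\tau_{e\to\xi})-\Phi(X^\tau_{e\to g})\big],$$
where the subscript means that entry $e$ is replaced by an independent copy of the indicated variable.

The summand does not involve the original entry $x_e$. We may therefore condition on $|x_e|\le2$, an event of probability at least $3/4$. Expand both terms around $X^\tau$, with $t=\xi-x_e$ and $t=g-x_e$. By admissibility, the Taylor polynomials of degree three have equal conditional expectations.

First take $\Phi=F$. Lemma 11 and (13) give
$$\Big|\frac d{d\tau}\mathbb EF(X^\tau)\Big|\le C\,\mathbb EF(X^\tau).$$
By Gronwall's inequality and Lemma 10, $F(X^1)\to0$ in probability. Thus $V/\|y\|=\sqrt{1-F}\to1$ in probability at both endpoints.

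Next take $\Phi=f\big((\log\|y\|+\ell/(3\beta))/\sqrt\ell\,\big)$, where $f$ and its first four derivatives are bounded by one. Lemma 11 with $\delta=\ell^{-1/2}$, together with (13), gives
$$|\mathbb E\Phi(X^1)-\mathbb E\Phi(X^0)|\le C\sum_{x\in\{\xi,g\}}\mathbb E\Big[(2+|x|)^4\min\big(1,\ \ell^{-1/2}\log(4+|x|)\big)\Big].$$
The right side tends to zero by dominated convergence. Hence (12) also holds for $X=X^1$.

It remains to pass from $V$ to the permanent, so we check that no coordinate of $\psi_\varnothing$ dominates. Put $W_i=n^{-1}\sum_j\|\psi_{(i,j)}\|^4$. We have $n^{-1}\sum_iW_i\le C\|y\|^2$, and $\|y\|$ is symmetric in the first $n-1$ rows. By exchangeability, $\mathbb E[W_1/\|y\|^2]\le C$. Thus $W_1=O_P(V^2)$.

The symmetry $\psi_{(1,k)}(j)=\psi_{(1,j)}(k)$ and (10) give
$$\psi_\varnothing(j)=n^{-1/2}\sum_kx_{1k}\,\psi_{(1,j)}(k).$$
Conditionally on all rows but the first, $\sum_j|\psi_\varnothing(j)|^4$ therefore has expectation at most $CW_1/n$. So
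$$\sum_j|\psi_\varnothing(j)|^4=O_P(V^2/n).$$

Now apply Lyapunov's central limit theorem to (11), conditionally on the first $n-1$ rows. It gives $\operatorname{per}X/\sqrt{n!\,V}\Rightarrow g$. Hence
$$\log|\operatorname{per}X|^2=\log n!+\log V+O_P(1),$$
and (12) proves Theorem 1. ∎
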